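\documentclass{llncs}
\usepackage[margin=1.1in]{geometry}
\usepackage{times,amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\plog}{\operatorname{polylog} n}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1\ }}

\begin{document}

\title{Information Dissemination in $\tO(n^{3/2})$ Rounds\\ in Adaptive Dynamic Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We consider the task of delivering $k$ tokens to all $n$ nodes of a
network that an adversary rewires in every round, subject only to
connectivity. Flooding takes $O(nk)$ rounds. With messages of
polylogarithmic size, the known network coding algorithms save only a
polylogarithmic factor, even if every topology is kept for a
polylogarithmic number of rounds.

We show that a polynomial speed-up is possible if a node can send a
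short message over each of its edges and get an answer before the
topology changes. In this setting, a randomized distributed algorithm
disseminates $k\ge n$ tokens in $\tO(n\sqrt k+k)$ rounds. In
particular, all-to-all dissemination takes $\tO(n^{3/2})$ rounds. For
$k\ge n^2$ the time is $\tO(k)$, which is optimal up to polylogarithmic
factors even for static networks. The graphs and the initial placement
of the tokens are arbitrary, the nodes use only private coins, and the
adversary sees the entire past execution.
\end{abstract}

\section{Introduction}

In a static network, $k$ pieces of information (tokens) can be
pipelined along a spanning tree and reach all $n$ nodes in $O(n+k)$
rounds. The adversarial dynamic networks of Kuhn, Lynch, and Oshman
\cite{KLO} have no lasting tree. One only knows that the graph of each
round is connected. A single token can still be flooded in $n-1$
rounds, which gives an $O(nk)$ algorithm. A basic question about these
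networks is whether any form of pipelining survives.

Dutta et al.\ \cite{DPRSV} and Haeupler and Kuhn \cite{HKuhn} gave
negative answers for token forwarding by local broadcast against a
strongly adaptive adversary. By \cite{HKuhn}, $nk/\plog$ rounds are
needed even with polylogarithmically many tokens per message, or with
polylogarithmic interval connectivity or vertex connectivity.

Two ways around these bounds have been proposed. The first is network
coding. It achieves $O(n+k)$ rounds, but with headers of $k$ bits
\cite{Hae}, and with short messages the known gain is polylogarithmic
\cite{HKarger}. The second is to let the adversary move first and to
let neighbors interact \cite{DPRSV}. The natural protocol for that
model is fast if every node starts with a random constant fraction of
the tokens, but no such guarantee was obtained for general inputs.

We work in the second setting, with one request and one answer per edge
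and round, and we allow erasure coding. All messages have $\plog$ bits.
The precise model is given in Section~\ref{sec:model}.

\begin{theorem}\label{thm:main}
In an always connected dynamic network with two-way rounds and an
adaptive adversary, $k$ arbitrarily placed tokens can be disseminated
with high probability in $\tO(n\sqrt{n+k}+k)$ rounds by a distributed
algorithm with messages of $\plog$ bits.
\end{theorem}

\paragraph{All-to-All Dissemination:} For $k=n$ the time is
$\tO(n^{3/2})$. Hence any function of $O(\log n)$-bit inputs, one per
node, can be computed within this time. The same exponent was obtained
in \cite{AALPR} by a centralized token-forwarding algorithm against an
oblivious adversary.

\paragraph{Optimal Throughput:} For $k\ge n^2$ the algorithm spends
$\plog$ rounds per token, where flooding spends $\Theta(n)$. A leaf of
a static network receives only $\plog$ bits per round, so the
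complexity in this range is $\tilde\Theta(k)$.

\paragraph{Stable Networks:} If the topology changes only every $T$
rounds, for a suitable $T=\plog$, then messages of $O(\log n)$ bits
suffice. If in addition the degrees are polylogarithmic, as in dynamic
paths and rings, the algorithm can be run by local broadcast and
against a strongly adaptive adversary (Corollary~\ref{cor:stable}).

\medskip
We do not reach near-linear time for $k=n$, and we prove no matching
lower bound for that case. The algorithm is not a token-forwarding
algorithm, and it does not apply to local broadcast on graphs that
change after every message. The logarithmic factors are large and have
not been optimized.

\section{Related Work}\label{sec:related}

\begin{table}[t]
\centering
\begin{tabular}{|l||c|c|c|}\hline
 algorithm & communication & adversary & rounds for $k=n$\\\hline\hline
 flooding \cite{KLO} & broadcast & strongly adaptive & $O(n^2)$\\\hline
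 any token forwarding \cite{DPRSV,HKuhn} & broadcast & strongly adaptive
   & $\tilde\Omega(n^2)$\\\hline
 network coding \cite{HKarger} & broadcast & adaptive & $n^2/\plog$\\\hline
 {\sc Rand-Diff} \cite{AALPR} & per edge & oblivious
   & $\tilde\Omega(n^{3/2})$\\\hline
 centralized forwarding \cite{AALPR} & per edge & oblivious
   & $\tO(n^{3/2})$\\\hline
 {\bf distributed, with coding} & per edge, two-way & adaptive
   & {\boldmath$\tO(n^{3/2})$}\\\hline
\end{tabular}\\[1mm]
\caption{Bounds for messages of polylogarithmic size and worst-case
initial placements. The last row is proven here.}\label{tab}
\end{table}

Table~\ref{tab} lists the closest results. Haeupler and Karger
\cite{HKarger} obtain a speed-up that is about quadratic in the message
size and in the number $T$ of rounds for which the topology is stable.
They also gather tokens at few nodes before coding, as we do in
Section~\ref{sec:gather}.

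Dutta et al.\ \cite{DPRSV} introduce the weakly adaptive model, in
which the adversary moves first and each edge can carry a different
token. In their protocol, neighbors communicate to sample a token that
only one of them has. It takes $\tO(n+k)$ rounds from a well-mixed
start, and they conjecture that it is efficient from any start.
Augustine et al.\ \cite{AALPR} show that the closely related protocol
{\sc Rand-Diff} needs $\tilde\Omega(n^{3/2})$ rounds. They give the
centralized algorithm in the table and leave open whether distributed
token forwarding can be subquadratic against an oblivious adversary.

Our proof borrows several tools. Moving packets from full buffers to
emptier ones is the idea of the Slide protocol \cite{Slide} and of
local balancing \cite{AL}. It has been combined with codes for
end-to-end communication \cite{Slide,ABO}. Lemmas~\ref{lem:balance}
and~\ref{lem:pump} are variants of this idea.
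Section~\ref{sec:mix} is a distributed form of the cut-matching game,
with random projections as in \cite{KRV} and an entropy potential as in
\cite{KKOV}. A sequential game for small sets appears in \cite{ALLS}.
Our colors are locality-sensitive hash values in the style of
\cite{DIIM}.

\section{Model and Problem Definition}\label{sec:model}

\paragraph{Dynamic Networks:} There are $n$ nodes with distinct
identifiers of $O(\log n)$ bits. At the start of each round, an
\emph{adaptive adversary} chooses a connected undirected graph on them.
It knows all states, all past messages, and all coins flipped so far.
The nodes then learn their neighbors and flip new private coins. Rounds
are \emph{two-way}: each node sends one message over each incident
edge, receives the messages sent to it, and then sends a second message
over each incident edge. Different edges may carry different messages.
Equivalently, every graph lasts for two ordinary unicast rounds.
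Messages have $\plog$ bits, and local computation is not restricted.

\paragraph{The Token Dissemination Problem:} At most $k\le n^{O(1)}$
distinct strings of $O(\log n)$ bits are placed at arbitrary nodes, and
every node has to learn all of them. The nodes know $n$ and $k$.

We assume that $n$ is large and put $\ell=\lceil\log_2n\rceil+2$. The
notation $\tO$ hides factors $\plog$. ``With high probability''
(w.h.p.)\ means with probability $1-n^{-c}$ for a constant $c$ of our
choice. We use polynomially many such events and omit the union bounds
over them.

A \emph{flood} is a sequence of $n$ rounds in which all nodes forward
the smallest values they have seen. With one flood, the nodes can agree
on a fresh random string of $\plog$ bits, drawn by the node with the
smallest identifier, or on a uniformly random node. If every node holds
a set, then with two floods they can w.h.p.\ estimate the size of the
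union within a factor $2$, by forwarding the smallest hash values
\cite{BJKST}. The same holds for the sum of the sizes, and $\plog$ such
estimates can be computed at once.

\section{Upper Bounds}

\subsection{General Technique and Balancing}\label{sec:balance}

Suppose that some nodes know all $k$ tokens. They can produce any
number of code symbols, any $k$ of which determine the tokens. In
$\tO(k)$ rounds, load balancing pushes about $k$ symbols into the rest
of the network, with about $\sqrt k$ symbols or fewer per node. So far
each symbol may have reached only one node, which is no better than
flooding. The main step is to show these symbols to about $\sqrt k$
nodes each, on average, in another $\tO(k)$ rounds. After about
$n/\sqrt k$ repetitions, every node can decode.

For the main step, the nodes repeatedly permute the contents of their
buffers. The adversary would like the same items to circulate within a
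small group of nodes. The members of such a group have similar buffers,
so hashing gives them the same color. The next lemma then forces
material out of every small color class. It moves objects called
\emph{bundles}, each of which fits into a message.

\begin{lemma}\label{lem:balance}
Let $1\le y\le n/8$ be an integer and let $H\ge2^{15}y$ be a multiple
of $8$. Suppose that each node holds $H$ bundles, that each bundle has
at most one color, and that no color is on more than $2yH$ bundles.
There is a protocol that only swaps bundles between neighbors, one for
one, such that after $O(yH\log n)$ rounds, w.h.p.\ no node has more
than $H/2$ bundles of any color.
\end{lemma}
\begin{proof}
Let $x_u(c)$ be the number of bundles of color $c$ at $u$, and let
$z_u(c)=\max\{x_u(c)-H/4,0\}$. Call $c$ \emph{frequent} at $u$ if
$x_u(c)\ge H/8$. Put $p=8y$.

In each round, every node $u$ selects its $d_u=\min\{\deg u,p\}$
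neighbors of smallest identifier. A fair coin makes it a proposer or a
responder. A proposer $u$ sends each selected neighbor the value $d_u$
and its frequent colors with their counts. For each of the at most
three colors $c$ with $z_u(c)>0$, it also offers that neighbor one
bundle of color $c$. Different offers use different bundles.

A responder $v$ handles its offers one at a time, and it updates its
buffer after each. It accepts an offer of color $c$ from $u$ if
$\gamma=z_u(c)-z_v(c)\ge48d_u$, where $z_u(c)$ is the announced value.
To choose what to return, it divides bundles into at most nine classes:
one for each frequent color of $u$, and one for everything else. In the
class of $c$, node $v$ has at least $48d_u$ bundles fewer than $u$. So
in some other class it has at least $6d_u$ more, and it returns a
bundle of that class in its second message. An offer that is not
accepted stays with the proposer.

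View the swaps of a round as happening one after the other. A proposer
$u$ takes part in at most $3d_u$ of them, so its true counts are always
within $3d_u$ of the announced ones. Let $\Psi_c=\sum_vz_v(c)^2$. An
accepted bundle of color $c$ lowers $\Psi_c$ by at least
$2(\gamma-3d_u-1)\ge\gamma$. A returned bundle that has a color either
moves to a node with strictly fewer bundles of that color, or leaves
the count there at most $H/8+3p\le H/4$. Hence neither $\Psi_c$ nor
$\max_vz_v(c)$ ever increases, for any $c$.

Fix $c$ and suppose that $z_{u_0}(c)>H/4$ at the start of a round. The
set $X=\{v:z_v(c)>0\}$ has fewer than $p\le n$ elements. Take a
shortest path $u_0,\dots,u_j$ to the set of nodes that lie outside $X$
or have degree above $p$. If $u_j\in X$, append a selected neighbor of
$u_j$ that lies outside $X$. Every node of the path selects its
successor. For $i\le j-2$, all neighbors of $u_i$ are in $X$, and no
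node is adjacent to more than three of these $u_i$. So the values
$d_{u_i}$ of the nodes with a successor sum to at most $3p+2p=5p$.

The differences $\gamma_i=z_{u_i}(c)-z_{u_{i+1}}(c)$ sum to more than
$H/4$. Those with $\gamma_i\ge96d_{u_i}$ therefore sum to at least
$H/4-480p\ge H/8$. For each such $i$, with probability $1/4$ node $u_i$
proposes and $u_{i+1}$ responds. In that case, either $u_{i+1}$ accepts
more than $\gamma_i/2$ offers of color $c$ before it handles the one
from $u_i$, or it accepts that offer with $\gamma\ge\gamma_i/2$. Either
way its swaps lower $\Psi_c$ by at least $\gamma_i/2$. Thus $\Psi_c$
drops by at least $H/64$ in expectation.

Since $\Psi_c\le2yH^2$, from any state the expected time until
$\max_vz_v(c)\le H/4$ is at most $128yH$. Markov's inequality, applied
to $O(\log n)$ consecutive intervals, gives the claim.\qed
\end{proof}

The adversary decides where bundles go. To limit what it can do with
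this power, we fill the bundles at random. We use the following
parameters, where $C$ is a large constant:
\[
\tau=\frac1{32\ell},\quad \rho=\frac12\sqrt{\frac\tau\ell},\quad
q=C\ell,\quad \delta=\frac{\rho}{32q\ell},\quad
I=\Big\lceil\frac{C\ell^2}{\delta^2}\Big\rceil,\quad
\eps=\frac\tau{I\ell},\quad b=\Big\lceil\frac{C\ell}{\eps^2}\Big\rceil .
\]
All of them lie between $1/\plog$ and $\plog$. We will always have
$H=O(n)$, and we put $M=Hb$.

A \emph{configuration} assigns $nM$ \emph{items} to the nodes, $M$ to
each. The nodes maintain up to $n$ configurations of the same items at
a time. A \emph{place} is a pair of a configuration and a node.

Suppose that in each configuration some nodes are colored, with at most
$2y$ nodes per color. In a \emph{shuffle}, the items at each place are
split, independently and uniformly at random, into $H$ numbered bundles
of $b$ items. The bundles inherit the color of the place.
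Lemma~\ref{lem:balance} is then applied to one configuration after the
other. For a given configuration, let $P_{wu}$ be the fraction of the
final bundles of $w$ that were formed at $u$. The matrix $P$ is doubly
stochastic.

A \emph{marking} specifies a set of marked items in each configuration.
Let $\mu_u$ and $\mu'_u$ be the fraction of marked items at $u$ before
and after the shuffle. The place of $w$ is \emph{biased} if
$\mu'_w>\sum_uP_{wu}\mu_u+\eps$.

\begin{lemma}\label{lem:bias}
Let $D\ge1$ be an integer, and fix a family of at most $e^{\eps^2DM/2}$
markings before a shuffle. W.h.p., each of them has fewer than $D$
biased places.
\end{lemma}
\begin{proof}
A bundle formed at $u$ contains $b\mu_u$ marked items in expectation.
If $D$ places are biased, then their $DH$ bundles together exceed their
expectations by more than $\eps DM$. Fix a marking, and fix $DH$
bundles by their places of formation and their numbers. Their items are
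samples without replacement, independent for different places. By
Hoeffding's inequality \cite[Theorems 1 and 4]{Hoe}, such an excess has
probability at most $e^{-2\eps^2DM}$. There are at most
$(n^2H)^{DH}\le e^{\eps^2DM/2}$ choices of bundles. So the failure
probability is at most $e^{-\eps^2DM}\le e^{-C\ell}$.\qed
\end{proof}

\subsection{Mixing at One Scale}\label{sec:mix}

The procedure $\textsc{Mix}(y)$ consists of $I$ shuffles. At its start,
each item is labeled with its current node, which we call its
\emph{origin}. In a given configuration, let $\phi_v(a)$ be the
fraction of the items at $v$ that have origin $a$. Then
$\sum_a\phi_v(a)=\sum_v\phi_v(a)=1$. Node $v$ can compute the vector
\[
\psi_v=\big(h(\phi_v(a))\big)_a,\qquad\text{where }
h(t)=\max\{\sqrt t-1/\sqrt y,\,0\}.
\]
Before each shuffle, one flood provides new, mutually independent
$\xi_1,\dots,\xi_q$ and $\sigma_1,\dots,\sigma_q$, which are used for
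all configurations. Each $\xi_j$ is a $2\ell$-wise independent vector
of signs, indexed by identifiers. Each $\sigma_j$ is a uniformly random
multiple of $1/(8q)$ in $[0,1)$. If $\|\psi_v\|<\rho$ in the Euclidean
norm, then $v$ has no color. Otherwise, its color is the list of the
integer parts of the numbers
\begin{equation}\label{eq:color}
\frac4\rho\langle\xi_j,\psi_v\rangle+\sigma_j,\qquad j=1,\dots,q .
\end{equation}

\begin{lemma}\label{lem:mix}
W.h.p., after $\textsc{Mix}(y)$, every node $v$ and every set $A$ of
origins satisfy $\sum_{a\in A}\phi_v(a)\le3\tau+8|A|/y$ in every
configuration.
\end{lemma}
\begin{proof}
Fix a configuration. We first examine the colors of one shuffle.

\emph{Color classes are small.} For any vector $z$, we have
$\E\langle\xi_j,z\rangle^4\le3\|z\|^4$. By the Paley--Zygmund
inequality, $|\langle\xi_j,z\rangle|\ge\|z\|/2$ with probability at
least $3/16$. So w.h.p.\ any two nodes of the same color satisfy
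$\|\psi_u-\psi_v\|\le\rho/2\le\|\psi_u\|/2$. The support of $\psi_v$
then carries at least $3/4$ of $\|\psi_u\|^2$. Each origin lies in the
support of at most $y$ vectors $\psi_v$. Summing over $v$ shows that at
most $4y/3$ nodes have the color of $u$, so Lemma~\ref{lem:balance}
applies.

\emph{Different colors are usually far apart.} Call $u$ \emph{deep} if
all its numbers \eqref{eq:color} are at distance at least $1/(8q)$ from
the integers. This has probability at least $1/2$. Since
$\E\langle\xi_j,z\rangle^{2\ell}\le(2\ell)^\ell\|z\|^{2\ell}$, w.h.p.\
$|\langle\xi_j,\psi_u-\psi_v\rangle|\le\ell\|\psi_u-\psi_v\|$ for all
$j,u,v$. Therefore
\begin{equation}\label{eq:far}
\|\psi_u-\psi_v\|\ge\delta\quad\text{if $u$ is deep, $\|\psi_u\|\ge2\rho$,
and $v$ does not have the color of $u$.}
\end{equation}
This includes the case that $v$ has no color, because $\rho\ge\delta$.

\emph{The potential.} Let $f(t)=t\ln(yt)-t+1/y$ for $t\ge1/y$, and let
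$f(t)=0$ for smaller $t$. On $[0,1]$, the function $f$ is nonnegative
and convex, and $0\le f'\le\ell$. Moreover,
\begin{align}
f(s)-f(t)-f'(t)(s-t)&\ge(h(s)-h(t))^2,\label{eq:breg}\\
f(t)&\le\ell\,h(t)^2.\label{eq:fh}
\end{align}
For $s,t\ge1/y$, inequality \eqref{eq:breg} reads
$s\ln(s/t)-s+t\ge(\sqrt s-\sqrt t)^2$. This follows from
$\ln x\ge1-1/x$ at $x=\sqrt{s/t}$. Raising a smaller $s$ or $t$ to
$1/y$ keeps the right side and does not increase the left side, which
settles the other cases. For \eqref{eq:fh}, write $t=r^2/y$ with
$1\le r\le\sqrt y$. Then $yh(t)^2=(r-1)^2$. The function
$yf(t)=2r^2\ln r-r^2+1$ vanishes together with its derivative at $r=1$,
and its second derivative is $4\ln r+4\le2\ell$.

Put $g(\phi)=\sum_af(\phi(a))$, so that $0\le g\le\ell$. Call $u$
\emph{useful} if it is deep and $g(\phi_u)>\tau$. By \eqref{eq:fh}, a
useful node has $\|\psi_u\|\ge2\rho$.

Let $\bar\phi_w=\sum_uP_{wu}\phi_u$. For a useful $u$, at least half of
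the final bundles of $w$ do not have the color of $u$. So
\eqref{eq:breg} and \eqref{eq:far} give
\begin{align*}
\sum_uP_{wu}\,g(\phi_u)-g(\bar\phi_w)
&\ge\sum_uP_{wu}\|\psi_u-h(\bar\phi_w)\|^2\\
&\ge\frac12\sum_{u,v}P_{wu}P_{wv}\|\psi_u-\psi_v\|^2
\ \ge\ \frac{\delta^2}4\sum_{u\text{ useful}}P_{wu}.
\end{align*}

Let $\phi'_w$ be the actual distribution at $w$ after the shuffle.
Apply Lemma~\ref{lem:bias} with $D=1$ to the at most $(n+1)^y$ markings
given by sets of at most $y$ origins. The origins with
$\phi'_w(a)>\max\{1/y,\bar\phi_w(a)\}$ form such a set, and only these
can have $f(\phi'_w(a))>f(\bar\phi_w(a))$. Hence w.h.p.\
$g(\phi'_w)\le g(\bar\phi_w)+\eps\ell$ for all $w$.

After $i$ shuffles, define
$G_u^i=\max\{g(\phi_u)-\tau-i\eps\ell,\,0\}$. We have $G_u^i\le\ell$,
and a deep node with $G_u^i>0$ is useful. The last two estimates
therefore give
\[
G_w^{i+1}\le\sum_uP_{wu}\,G_u^i
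\Big(1-\frac{\delta^2}{4\ell}\,\mathbf 1[u\text{ is deep}]\Big).
\]
Let $\Phi_i=\sum_uG_u^i$, and set $\Phi_i=0$ if one of the high
probability events has failed. Summing over $w$ yields
$\E\Phi_{i+1}\le(1-\delta^2/(8\ell))\,\E\Phi_i$. As $\Phi_0\le n\ell$,
w.h.p.\ $\Phi_I\le\tau$. Then $g(\phi_v)\le3\tau$ for all $v$. Finally,
$f(t)\ge t$ for $t\ge e^2/y$, so $t\le f(t)+8/y$ for all $t$. Summing
this over $A$ proves the lemma.\qed
\end{proof}

\subsection{Mixing at All Scales}\label{sec:stir}

Let $Y=2^J$ with $n^{1/10}\le Y\le n/(2^{11}\ell)$, and fix
$H=2^{23}\ell Y$. Thus $M=\tilde\Theta(Y)$. The procedure
$\textsc{Stir}$ builds a binary tree of configurations, one level at a
time. Level $0$ is a given configuration. To obtain level $i$, the
nodes make two copies of each configuration of level $i-1$ and apply
$\textsc{Mix}(y_i)$ to all $2^i$ copies together, where
$y_i=512\,\ell\,2^{J-i}$. The $Y$ configurations of level $J$ are
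\emph{final}.

Since $2^iy_i$ does not depend on $i$, $\textsc{Stir}$ takes $\tO(Y^2)$
rounds and $\plog$ floods. The next lemma implies that each node sees
$\tilde\Omega(Y^2)$ different items in the final configurations. It
holds for all sets $U$ simultaneously, so $U$ may depend on the
execution.

\begin{lemma}\label{lem:stir}
Let $L=\ell Ib/\tau$. W.h.p., the following holds for every integer
$s\ge1$ and every set $U$ of at most $sM$ items. In all but at most
$Ls$ final configurations, no node holds more than $M/4$ items of $U$.
\end{lemma}
\begin{proof}
We may assume that $s\le n$. Put $D=sb$ and $\theta_i=(6i+1)\tau$. A
place of level $i$ is \emph{hot} if more than a $\theta_i$-fraction of
its items are in $U$. A configuration is \emph{eligible} if it is the
root or its parent is clean. An eligible configuration of level $i$ is
\emph{clean} if it has fewer than $2^{J-i}$ hot places.

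We claim that on every level, the eligible configurations together have
at most $ID/\tau$ hot places. The root has at most $s/\tau$. Consider
level $i\ge1$. In each eligible configuration, let $A$ be the set of
nodes that are hot in the parent. Then $|A|<2^{J-i+1}$. By
Lemma~\ref{lem:mix}, the items with origin in $A$ end up as at most a
$4\tau$-fraction of each buffer.

Mark the items of $U$ whose origin is not in $A$. After each shuffle,
remove all marks at biased places. Before any shuffle, the current
marking is determined by $U$ and the execution so far. There are at
most $(nM+1)^{sM}\le e^{\eps^2DM/2}$ sets $U$. So by
Lemma~\ref{lem:bias}, w.h.p.\ each shuffle has fewer than $D$ biased
places, for all $U$ at once. In total, at most $IDM$ marks are removed.

By induction over the shuffles, the final marked fraction at each place
is at most $\theta_{i-1}+I\eps\le\theta_{i-1}+\tau$. A place can
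therefore be hot only if more than $\tau M$ of its items have lost
their mark. This proves the claim.

It follows that level $i$ has at most $ID/(\tau2^{J-i})$ eligible
configurations that are not clean. Each has $2^{J-i}$ final
descendants. So at most $(J+1)ID/\tau\le Ls$ final configurations are
not clean. A clean final configuration has no hot place, and
$\theta_J\le1/4$.\qed
\end{proof}

\subsection{A Single Source}\label{sec:single}

Suppose that one node, the source, holds a \emph{block} of $\kappa$
records of $\plog$ bits each. We view the records as the coefficients
of a polynomial over a large enough field of characteristic $2$. A
\emph{symbol} is a point together with the value of the polynomial at
that point. Any $\kappa$ distinct symbols determine the block. A node
that knows the block makes a \emph{fresh} symbol by using its
identifier and a counter as the point.

Each node $v$ stores a set $B_v$ of at most $\kappa$ symbols, which is
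initially empty. It is \emph{informed} if it is the source or
$|B_v|=\kappa$. We choose $Y$ as in Section~\ref{sec:stir} and such
that $YM\le\kappa$. The algorithm works in \emph{periods}, and the set
of informed nodes is updated only between periods. Consider a period
with $n'\ge1$ uninformed nodes, and put $W=\min\{n',Y\}\,M/4$. The
period starts with the following step.

\begin{lemma}\label{lem:pump}
In $2YM$ rounds, at least $W$ fresh symbols can be placed at uninformed
nodes, each at exactly one node and at most $M$ at any node.
\end{lemma}
\begin{proof}
The \emph{height} $x_v$ of an uninformed node is the number of symbols
currently placed at it. Informed nodes have height $M$ and make fresh
symbols as needed. Order the nodes by height, breaking ties by
identifier. An edge is \emph{mutual} if its lower end is the lowest
neighbor of its upper end, and its upper end is the highest neighbor of
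its lower end.

In each round, one symbol moves down every mutual edge whose height
difference is at least $2$. To implement this, the first messages carry
the heights. In the second messages, each node names its highest
neighbor and, if the difference is at least $2$, offers a symbol to its
lowest neighbor. Both ends then know whether the move takes effect.

Sums below range over the uninformed nodes. The total $\sum x_v$ never
decreases. Suppose that it is below $W$. Then some node has height
below $M/4$, and fewer than $Y$ uninformed nodes have height at least
$M/2$. For every integer $j\in(M/2,M]$, some edge joins a height at
least $j$ to a height below $j$. Among these edges, one whose ends are
farthest apart in the order is mutual. It has height difference $1$ for
fewer than $Y$ values of $j$. So the height differences of the moves
add up to at least $M/2-Y\ge M/4$.

A node sends at most one symbol and receives at most one. Hence a move
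with difference $\gamma\ge2$ raises $\sum(M^2-(M-x_v)^2)$ by at least
$2(\gamma-1)\ge\gamma$. This sum is at most $2M\sum x_v$. After $2YM$
such rounds, we would have $\sum x_v\ge YM/4\ge W$.\qed
\end{proof}

Each node now creates $M$ items and \emph{loads} each symbol placed at
it onto an item of its own. The other items are empty. The loaded items
may be too thinly spread for Lemma~\ref{lem:stir} to say anything about
them, so we double them repeatedly. Let $t^*=\lceil\log_2(8n)\rceil$.
For $t=0,\dots,t^*-1$, \emph{stage} $t$ has three steps.
\begin{enumerate}
\item Run $\textsc{Stir}$ on the current configuration. Whenever an
informed node sends an item, it loads a fresh symbol onto it, replacing
any previous one.
\item Each uninformed node $w$ lists the distinct pairs of an item and
its symbol that it holds in final configurations. For each pair
independently, it \emph{picks} the symbol with probability $2^{-t}$. It
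adds the picked symbols to $B_w$ as long as there is room.
\item The nodes use a flood to choose a uniformly random final
configuration, which becomes the current one. An uninformed node is
\emph{full} in a configuration if more than $M/2$ of its items are
loaded. Full nodes empty their items. Every other uninformed node
copies the symbol of each loaded item onto a different empty item.
\end{enumerate}
A period takes $\tO(Y^2)$ rounds and $\plog$ floods. Let $L'=256Lt^*$.
Call the period \emph{successful} if in one of its stages there are at
least $\min\{n',Y\}\,YM/L'$ pairs of a node and a symbol that it picks.

\begin{lemma}\label{lem:period}
Whatever happened before, a period is successful with probability at
least $1/2$. W.h.p., no symbol is picked by more than $2Yt^*$ nodes.
\end{lemma}
\begin{proof}
Within a stage, symbols do not move between items. So by induction,
each symbol occurs on at most $2^t$ different items at uninformed nodes
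in stage $t$. It is then in at most $2^tY$ listed pairs, and w.h.p.\ at
most $2Y$ nodes pick it in this stage. This proves the second claim.

Let $R_t$ be the number of loaded items at uninformed nodes before
stage $t$. Every bundle received from an informed node is fully loaded,
so no swap decreases this number. Let $F_t$ be the number of full nodes
in the configuration chosen in step~3. Then $R_{t+1}\ge2(R_t-MF_t)$.
Since $R_0\ge W$ and $R_{t^*}/2^{t^*}\le M/8\le W/2$, we always have
\begin{equation}\label{eq:loss}
\sum_t\frac{MF_t}{2^t}\ge\frac W2 .
\end{equation}

Let $\bar F_t$ be the average number of full nodes in the final
configurations of stage $t$. It is the conditional expectation of $F_t$
just before step~3. Call the stage \emph{rich} if
$M\bar F_t/2^t\ge W/(8t^*)$. The stages that are not rich contribute at
most $W/8$ to \eqref{eq:loss} in expectation. By Markov's inequality,
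some stage is rich with probability at least $3/4$.

Consider a rich stage $t$ and a node $w$ that is full in $e_w\ge1$
final configurations. Let $U_w$ be the set of items that are loaded and
at $w$ in at least one of these. Then $|U_w|>M/2$, so
$\lceil|U_w|/M\rceil\le2|U_w|/M$. Lemma~\ref{lem:stir} gives
$e_w\le2L|U_w|/M$. Thus
\[
\sum_w|U_w|\ \ge\ \frac{MY\bar F_t}{2L}\ \ge\ \frac{2^t\,YW}{16Lt^*}.
\]
Node $w$ lists at least $|U_w|$ pairs. A symbol that occurs in
$j\le2^t$ of them is picked with probability at least $j\,2^{-t-1}$. So
the expected number of pairs of a node and a picked symbol is at least
$YW/(32Lt^*)=n^{\Omega(1)}$. The picks are independent, so w.h.p.\ the
number is at least half of this, as required.\qed
\end{proof}

From each successful period, \emph{count} the picks of one stage that
witnesses its success. A node picks at most $YM\le\kappa$ symbols in a
stage. It stores all its picks, except possibly in the period in which
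it becomes informed. Hence at all times
\begin{equation}\label{eq:count}
\text{the number of counted picks of $v$ is at most }2|B_v|\le2\kappa .
\end{equation}

\begin{theorem}\label{thm:single}
For $n\le\kappa\le n^2\plog$, a block of $\kappa$ records can w.h.p.\
be sent from one node to all nodes in $\tO(n\sqrt\kappa)$ rounds.
\end{theorem}
\begin{proof}
We can choose $Y=\tilde\Theta(\sqrt\kappa)$. A period then takes
$\tO(\kappa)$ rounds, including the floods. By \eqref{eq:count}, at
most $2n\kappa L'/(Y^2M)=\tO(n/\sqrt\kappa)$ successful periods have
$n'\ge Y$. Afterwards, again by \eqref{eq:count}, $n'$ is halved within
$4\kappa L'/(YM)+1=\tO(1)$ successful periods. By
Lemma~\ref{lem:period}, $\tO(n/\sqrt\kappa+1)$ periods suffice
w.h.p.\qed
\end{proof}

\subsection{Arbitrary Initial Placements}\label{sec:gather}

To reduce the number of sources, we run the single-source algorithm for
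each of them for a short time only. Possibly no further node can decode
at that point, but a few random nodes together hold enough symbols.
These symbols become the new records.

\begin{lemma}\label{lem:gather}
Let $n\le K\le n^2\plog$ and $m\le\min\{n,\sqrt K\plog\}$. Suppose that
$m$ commonly known nodes hold at most $K$ records of $\plog$ bits in
total. In $\tO(n\sqrt K)$ rounds, w.h.p.\ one can produce $O(K)$ new
records that determine the old ones, are longer by $O(\log n)$ bits,
and are held by $O(\sqrt m\log n)$ commonly known nodes.
\end{lemma}
\begin{proof}
We can afford $\tO(m)$ floods. The holders announce how many records
they have and, with padding, cut them into at most $2m$ blocks of
$\kappa=\lceil K/m\rceil$ records. We have $\kappa\ge n^{1/3}$ and
$\sqrt\kappa\le(n/\sqrt m)\plog$. So we can choose
$Y=\tilde\Theta(\sqrt\kappa)$ with $YM\le\kappa$ and
$Y\le n/(2^{11}\ell\sqrt m)$.

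Run the periods of all blocks in lockstep, with shared floods. A period
then takes $\tO(m\kappa+n)=\tO(K)$ rounds. Each random string is still
drawn after the configurations to which it is applied have been fixed,
so Lemma~\ref{lem:period} holds for every block.

Fix a block and let $S=\sum_v|B_v|$. As long as
$S<\kappa n/(2\sqrt m)$, we have $n'\ge Y$. By \eqref{eq:count}, this
can last for at most $\kappa nL'/(\sqrt m\,Y^2M)+1$ successful periods.
So after $\tO(n/\sqrt K+1)$ periods, w.h.p.\ $S\ge\kappa n/(2\sqrt m)$.
Each symbol is stored by at most $2Yt^*\le n/(16\sqrt m)$ nodes. Any
$4\kappa$ symbols therefore contribute at most $S/2$ to $S$.

Draw independent uniformly random nodes $v_1,v_2,\dots$. While
$B_{v_1}\cup\dots\cup B_{v_j}$ has fewer than $4\kappa$ elements, the
next node adds at least $S/(2n)$ new ones in expectation, and it never
adds more than $\kappa$. The expected number of draws needed to reach
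$4\kappa$ is thus at most $10\kappa n/S$. Let $N$ be this number
rounded up to a power of two. It is a stopping time, and by Wald's
identity,
\[
\E N\le\frac{20\kappa n}S\le40\sqrt m,\qquad
\E\sum_{j\le N}|B_{v_j}|=\frac Sn\,\E N\le20\kappa .
\]
With probability at least $1/2$, we have both $N\le160\sqrt m$ and
$\sum_{j\le N}|B_{v_j}|\le80\kappa$.

The nodes draw $O(\log n)$ independent lists of
$\lceil160\sqrt m\rceil$ nodes, which serve for all blocks. For each
block, each list, and each prefix whose length is a power of two, they
estimate the size of the union and the sum of the sizes within a factor
$2$. This takes $O(1)$ floods per block. W.h.p., each block has a
prefix whose estimated union is at least $2\kappa$ and whose estimated
sum is at most $160\kappa$. The nodes of this prefix hold at most
$320\kappa$ symbols of the block, and at least $\kappa$ of them are
distinct. These symbols, tagged with the index of the block, are the
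new records.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
As $k$ is only an upper bound, we may assume that $k\ge n$. If $k>n^2$,
a shared $O(\log n)$-wise independent hash function splits the tokens
into $\lceil2k/n^2\rceil$ groups, w.h.p.\ of at most $n^2$ tokens each,
and we handle the groups in turn. So let $n\le k\le n^2$.

First hash the tokens pairwise independently to $4k$ time slots of
$\lceil n/\sqrt k\rceil$ rounds each. In every slot, each node that
knows a token of that slot forwards one to all its neighbors. A token
is alone in its slot with probability at least $3/4$. After $O(\log n)$
repetitions, w.h.p.\ every token is known to at least $n/\sqrt k$
nodes. This takes $\tO(n\sqrt k)$ rounds. We call the nodes that know a
token at this moment its \emph{keepers}.

For $j=0,\dots,\lceil\log_2\sqrt k\rceil$, we now disseminate all
tokens that have at least $n/2^j$ keepers. Draw $C2^j\ell$ random
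nodes. The records of a drawn node are the tokens that it keeps and
that were not disseminated in an earlier iteration. W.h.p., they
include all remaining tokens with at least $n/2^j$ keepers. By
induction, every remaining token has fewer than $2n/2^j$ keepers, so
w.h.p.\ only $O(\log n)$ of its keepers are drawn. There are thus
$O(k\log n)$ records.

Apply Lemma~\ref{lem:gather} until $O(\log^2n)$ holders remain. This
takes $O(\log\log n)$ applications, and each multiplies the bound on
the number of records by an absolute constant. So there are always at
most $k\plog$ records of $\plog$ bits. Each remaining holder sends its
records to all nodes by Theorem~\ref{thm:single}, and every node undoes
the encodings in reverse order. An iteration takes $\tO(n\sqrt k)$
rounds, and after the last one all tokens have been disseminated.\qed
\end{proof}

\subsection{Stable Networks}

A network is \emph{$T$-stable} if its graph changes only once every $T$
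rounds \cite{HKarger}. Here rounds are ordinary ones, with a single
message per edge and direction.

\begin{corollary}\label{cor:stable}
For some $T=\plog$, the bound of Theorem~\ref{thm:main} holds in
$T$-stable networks with unicast messages of $O(\log n)$ bits. For
every polylogarithmic bound on the degrees, there is also a $T=\plog$
for which it holds with local broadcast of $O(\log n)$-bit messages and
a strongly adaptive adversary.
\end{corollary}
\begin{proof}
Each stable interval simulates one two-way round, with the messages
sent in pieces. With local broadcast, a node labels each piece with its
own identifier and that of the addressee, and it serves its neighbors
one after the other. In the first round of an interval, the nodes only
announce their identifiers. They flip the coins for the interval
afterwards, when its graph is already fixed.\qed
\end{proof}

\end{document}
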